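\documentclass[a4paper,10pt]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{main}{Theorem}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{remark}
\newtheorem{oss}[teo]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\GG}{\mathcal G}
\newcommand{\KK}{\mathcal K}
\newcommand{\EE}{\mathcal E}
\newcommand{\WW}{\mathcal W}
\newcommand{\HH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}

\title{Uniqueness of blow-ups outside a set of codimension four\\ for the lower dimensional obstacle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every $s\in(0,1)$, solutions of the lower dimensional obstacle problem in $\R^n$ have a unique and nondegenerate blow-up outside a set of Hausdorff dimension at most $n-4$. The best earlier bound known to us is $n-3$, for $s=1/2$. The main tool is an \emph{epiperimetric inequality} that holds at every frequency, with an error measuring the dependence on $n-3$ of the variables. It requires no classification of homogeneous solutions.
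\end{abstract}

\section*{Introduction}

In the lower dimensional obstacle problem one minimizes a weighted Dirichlet energy under a sign constraint on a hyperplane. It includes the Signorini problem, and it is the local form of the obstacle problem for $(-\Delta)^s$ in $\R^{n-1}$ \cite{CS}.

Let $n\ge4$, $s\in(0,1)$, $a:=1-2s$ and $\mu_a:=|x_n|^a\mathcal L^n$. Functions are always even in $x_n$, and $\Omega':=\Omega\cap\{x_n=0\}$. We call $u\in H^1_{loc}(\Omega,\mu_a)$ a \emph{solution} in $\Omega$ if $u\ge0$ on $\Omega'$ and
\begin{equation}\label{VI}
\int\nabla u\cdot\nabla\xi\,d\mu_a\ge0
\end{equation}
for all compactly supported $\xi\in H^1(\Omega,\mu_a)$ with $u+\xi\ge0$ on $\Omega'$. The free boundary $\Gamma(u)$ is the relative boundary of $\{u=0\}\cap\Omega'$ in $\Omega'$. For $x_0\in\Gamma(u)$, Almgren's \emph{frequency function}
\[
N^{x_0}(r):=\frac{r\int_{B_r(x_0)}|\nabla u|^2\,d\mu_a}{\int_{\partial B_r(x_0)}u^2\,|x_n|^a\,d\HH^{n-1}}
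\]
has a limit $\lambda\ge1+s$ as $r\downarrow0$, the frequency of $x_0$. Let $\Gamma_\lambda(u)$ be the set of free boundary points of frequency $\lambda$. At such a point the functions
\[
u_{x_0,r}(x):=r^{-\lambda}u(x_0+rx),
\]
normalized in $L^2$, subconverge to $\lambda$-homogeneous solutions, the \emph{blow-ups}. It is a basic open question whether the blow-up is independent of the subsequence.

At \emph{regular points}, where $\lambda=1+s$, uniqueness follows from \cite{ACS,CSS}. Proofs through an epiperimetric inequality in the sense of Weiss \cite{W} were given in \cite{FS,GPS,GPPS} and by Geraci \cite{G}.

At \emph{singular points}, where $\lambda$ is an even integer, uniqueness is due to Garofalo and Petrosyan \cite{GP} and to Garofalo and Ros-Oton \cite{GR}. Logarithmic epiperimetric inequalities were proved in \cite{CSV,C}.

For $s=1/2$, uniqueness also holds at odd frequencies \cite{SY1,CV}, which can occur on the free boundary \cite{FR}, and at half-space blow-ups of frequency $7/2$ in $\R^3$ \cite{SY2}.

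Without restrictions on the frequency, the blow-up is unique at $\HH^{n-2}$-almost every point, by work of Focardi and Spadaro \cite{FS18} and of Colombo, Spolaor and Velichkov \cite{CSV2}. For $s=1/2$, Franceschini and Serra \cite{FrS} obtained an expansion of the solution, and hence uniqueness, outside a set of dimension $n-3$. These results rest on the list of homogeneous solutions of two variables. The next stratum consists of points with a blow-up depending on three variables, and no list of those is known.

The aim of this paper is to settle the question on that stratum, up to a set of one dimension less. We write
\[
x=(y,z),\qquad y\in\R^{n-3},\quad z=(z_1,z_2,z_3)\in\R^3,\quad z_3=x_n .
\]
Let $\mathfrak F$ be the set of $\lambda\ge1$ for which there is a nonzero $\lambda$-homogeneous solution depending only on $z$.

\begin{main}[Uniqueness of blow-ups]\label{t:main}
Let $u\not\equiv0$ be a solution in $B_1\subset\R^n$. There is a set $\Sigma$ with $\dim_\HH\Sigma\le n-4$ such that, at every $x_0\in\Gamma(u)\setminus\Sigma$:
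\begin{itemize}
\item[(i)] the frequency $\lambda$ belongs to $\mathfrak F$, which is a locally finite subset of $[1,\infty)$;
\item[(ii)] as $r\downarrow0$, $u_{x_0,r}$ converges locally uniformly to a nonzero $\lambda$-homogeneous solution $u_{x_0}$;
\item[(iii)] if $s\neq1/2$, then $\|u_{x_0,r}-u_{x_0}\|_{L^2(\partial B_1,|x_n|^a)}=O(|\log r|^{-\alpha})$ with $\alpha=\alpha(n,s,\lambda)>0$.
\end{itemize}
\end{main}

We do not know whether (ii) holds at every point. To state the inequality behind the theorem, we introduce the Weiss energy
\[
W_\lambda(v):=\int_{B_1}|\nabla v|^2\,d\mu_a-\lambda\int_{\partial B_1}v^2\,|x_n|^a\,d\HH^{n-1}
\]
and the class $\mathfrak A_c:=\{v\in c+H^1_0(B_1,\mu_a): v\ge0\text{ on }B_1'\}$. A \emph{gauge} is a nondecreasing function $\omega$ on $[0,\infty)$ such that
\[
0<\omega(t)\le t\quad\text{for }t>0,\qquad \omega(0)=0,\qquad\int_0^1\frac{dt}{\sqrt{\omega(t)}}<\infty .
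\]
It is a \emph{power gauge} if it is a multiple of $t^{1+\gamma}$ near $0$, with $\gamma\in(0,1)$.

\begin{main}[Epiperimetric inequality]\label{t:epi}
Let $\lambda\ge1$ and $M>0$. There is a gauge $\omega$, depending only on $n,s,\lambda,M$, with the following property. If $c$ is $\lambda$-homogeneous, $c\ge0$ on $B_1'$ and $\|c\|_{H^1(B_1,\mu_a)}\le M$, then
\[
\inf_{v\in\mathfrak A_c}W_\lambda(v)\le W_\lambda(c)-\omega\big(|W_\lambda(c)|\big)+\int_{B_1}|\nabla_yc|^2\,d\mu_a .
\]
If $s\ne1/2$, then $\omega$ can be taken to be a power gauge.
\end{main}

The epiperimetric formulation follows \cite{G}, and our comparison step resembles the argument of that paper, which goes back to \cite{FS}. There one subtracts from $c$ the nearest homogeneous solution. If the inequality fails, the difference almost minimizes a convex auxiliary functional, and this forces it to be smaller than it is. That argument needs the explicit cone of $(1+s)$-homogeneous solutions. We compare with a finite dimensional family of minimizers of convex auxiliary functionals on $\mathbb S^2$, by a direct estimate. The contact sets of these minimizers consist of boundedly many arcs. Their energy is governed by a function of the endpoints which is definable in an o-minimal structure, even when endpoints collide. Kurdyka's gradient inequality \cite{K} then takes the place of the classification. Finally, the error term is small wherever points of the same frequency spread in $n-3$ directions, and a covering argument shows that this suffices outside a set of dimension $n-4$.

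Several ideas come from elsewhere. The use of gradient inequalities for uniqueness is due to Simon \cite{S83}, and their link with epiperimetric inequalities was developed in \cite{ESV,CSV3}; see also \cite{CV2}. Simon \cite{S95} combined a gradient inequality on the cross-section of a cylinder with the density drop at nearby points. Our counting of scales follows \cite{CN,NV}, and the control of tangential derivatives by the frequency drop is as in \cite{FS18}. Finiteness of contact arcs for analytic data goes back to Lewy \cite{L}. The Appendix is related to the analytic treatment of small holes in \cite{DLM} and to Kaiser's o-minimality results for the Dirichlet problem \cite{Ka}.

The paper is organized as follows. Sections~\ref{s:prel} and~\ref{s:freq} collect preliminary results and the properties of the frequency. Section~\ref{s:aux} studies the auxiliary functionals. Section~\ref{s:epi} proves the epiperimetric inequality and derives the decay of the frequency, nondegeneracy and uniqueness. Section~\ref{s:size} completes the proof of Theorem~\ref{t:main}. The definability result is proved in the Appendix.

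\section{Preliminary results}\label{s:prel}

We use the regularity theory of \cite{CSS} in the local form of \cite[Theorem 2.1]{FS18}.

\begin{teo}\label{t:reg}
Let $u$ be a solution. Then $u$, $\partial_1u,\dots,\partial_{n-1}u$ and $x_n^a\partial_nu$ are locally H\"older continuous in $\{x_n\ge0\}$, with norms controlled by the $L^2(\mu_a)$ norm of $u$. On $\{x_n=0\}$ the function $g:=-\lim_{x_n\downarrow0}x_n^a\partial_nu$ satisfies $g\ge0$ and $ug=0$.
\end{teo}

\begin{lem}\label{l:sub}
Let $u$ be a solution in $B_{r+1}(x_0)$, with $r\ge1$ and $x_0\in\{x_n=0\}$. Let $w$ be one of the functions $u$, $\partial_iu$ with $i<n$, or $(x-x_0)\cdot\nabla u-\lambda u$. Then
\[
\sup_{B_r(x_0)}|w|\le C(n,s,r)\,\|w\|_{L^2(B_{r+1}(x_0)\setminus B_{r-1}(x_0),\,\mu_a)} .
\]
\end{lem}

\begin{proof}
Let $v$ be another solution. On $\{u>v\}$ we have $\operatorname{div}(|x_n|^a\nabla u)=0\ge\operatorname{div}(|x_n|^a\nabla v)$, and symmetrically on $\{v>u\}$. So $|u-v|$ is a subsolution. The maximum principle and the local bound of \cite{FKS}, applied on balls centered on $\partial B_r(x_0)$, give the estimate for $u-v$, with a slightly thinner annulus. Take $v=0$, $v=u(\cdot+te_i)$ or $v=e^{-\lambda t}u(x_0+e^t(\cdot-x_0))$. In the last two cases divide by $t$ and let $t\to0$.
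\end{proof}

The minimum of two gauges is a gauge, and so is $c\,\omega(c'\,\cdot)$ for $c,c'\in(0,1]$. Since $t/\sqrt{\omega(t)}\le\int_0^t\omega^{-1/2}$, every gauge satisfies
\begin{equation}\label{g1}
\lim_{t\downarrow0}t^2/\omega(t)=0 .
\end{equation}
Moreover, for $A,B\ge0$ and $C\ge1$,
\begin{equation}\label{g2}
A\le C(B+\delta^2)\ \text{ and }\ \omega(B)\le C\delta^2\quad\Longrightarrow\quad C^{-1}\omega\big(A/(2C)\big)\le\delta^2 ,
\end{equation}
because $A/(2C)\le\max\{B,\delta^2\}$.

If $s=1/2$, \emph{definable} means definable in $\R_{\rm an,exp}$, the real field with restricted analytic functions and the exponential. If $s\neq1/2$, it means definable in $\R_{\rm an}^\R$, where the exponential is replaced by all real powers. Both structures are o-minimal \cite{DM,M}. In particular, a definable function of one variable is monotone on some interval $(0,t_0)$. In $\R_{\rm an}^\R$ it is also either zero or asymptotic to a multiple of a power as $t\downarrow0$ \cite{M}.

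\begin{teo}[Kurdyka]\label{t:kur}
Let $f$ be a definable $C^1$ function on a bounded open subset of $\R^d$. There are $t_0>0$ and a gauge $\omega$ such that $\omega(|f|)\le|\nabla f|^2$ wherever $|f|\le t_0$. If $s\ne1/2$, then $\omega$ can be taken to be a power gauge.
\end{teo}

\begin{proof}
Apply \cite[Theorem 1]{K} to $f$ on $\{f>0\}$ and to $-f$ on $\{f<0\}$. This gives a positive, increasing, definable $C^1$ function $\Psi$ with $\Psi'(|f|)|\nabla f|\ge1$ where $0<|f|\le t_0$. Adding $2\sqrt t$ to $\Psi$ and reducing $t_0$, we may assume that $\Psi'\ge t^{-1/2}$ and that $\Psi'$ decreases on $(0,t_0]$. Take $\omega(t)=\Psi'(\min\{t,t_0\})^{-2}$. If $s\ne1/2$, the integrable function $\Psi'$ is $O(t^{-\vartheta})$ for some $\vartheta\in(1/2,1)$.
\end{proof}

\section{Frequency formula and blow-ups}\label{s:freq}

Let $u\not\equiv0$ be a solution in a ball, let $x_0\in\{x_n=0\}$, and fix $\lambda\ge1$. Set
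\[
H^{x_0}(r):=\int_{\partial B_1}u_{x_0,r}^2\,|x_n|^a\,d\HH^{n-1},\qquad W^{x_0}(r):=W_\lambda(u_{x_0,r}).
\]
We omit $x_0$ when it is the origin. The following formulas of Almgren and Weiss type can be found in \cite{CSS,GR,FS18}.

\begin{teo}\label{t:mon}
The function $H^{x_0}$ is positive, $N^{x_0}$ is nondecreasing, and
\begin{gather}
W^{x_0}=H^{x_0}\,(N^{x_0}-\lambda),\qquad r\,(H^{x_0})'=2W^{x_0},\label{HW}\\
r\,(W^{x_0})'=2\int_{\partial B_1}\big(x\cdot\nabla u_{x_0,r}-\lambda u_{x_0,r}\big)^2|x_n|^a\,d\HH^{n-1}.\label{Weiss}
\end{gather}
\end{teo}

In particular, if $x_0\in\Gamma_\lambda(u)$, then $W^{x_0}\ge0$ and $H^{x_0}$ is nondecreasing. We also use Almgren's stratification principle; see \cite{Wh} and \cite[Section 8]{FS18}.

\begin{teo}\label{t:strat}
Blow-ups at points of $\Gamma_\lambda(u)$ are nonzero $\lambda$-homogeneous solutions. The set of points of $\Gamma(u)$ at which no blow-up is invariant under translations along an $(n-3)$-dimensional subspace of $\{x_n=0\}$ has Hausdorff dimension at most $n-4$.
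\end{teo}

\section{The auxiliary functionals}\label{s:aux}

Fix $\lambda\ge1$ and put $\kappa:=\lambda(\lambda+1+a)$. On the unit sphere $\mathbb S^2\subset\R^3$ we use the measure $\sigma:=|z_3|^a\HH^2$, and $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\sigma)$. Let $X$ be the space of even functions in $H^1(\mathbb S^2,\sigma)$; it embeds compactly in $L^2(\sigma)$. Let $\T$ be the equator and $\KK:=\{\phi\in X:\phi\ge0\text{ on }\T\}$. Define
\[
F(\phi,\psi):=\int_{\mathbb S^2}(\nabla\phi\cdot\nabla\psi-\kappa\,\phi\psi)\,d\sigma,\qquad F(\phi):=F(\phi,\phi).
\]
Let $\phi\in X$ and $h(y,z):=|z|^\lambda\phi(z/|z|)$. An integration by parts in $r=|z|$ gives
\begin{equation}\label{polar}
\int\nabla h\cdot\nabla\xi\,d\mu_a=\iint r^{\lambda+a}F\big(\phi,\xi(y,r\,\cdot)\big)\,dr\,dy
\end{equation}
for compactly supported $\xi\in H^1(\R^n,\mu_a)$.

By the weighted Poincar\'e inequality we can fix $\ell>0$ so small that the band $Z:=\mathbb S^2\cap\{|z_3|<\ell\}$ satisfies
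\begin{equation}\label{band}
F(\phi)>0\quad\text{for all }\phi\in X\setminus\{0\}\text{ vanishing outside }Z .
\end{equation}

\begin{lem}\label{l:coer}
There are $\Lambda,c>0$ and a finite dimensional space $V\subset L^2(\sigma)$ of even functions vanishing on $Z$ such that, with $\Pi$ the orthogonal projection onto $V$,
\[
F(\phi)+\Lambda\|\Pi\phi\|^2\ge c\|\phi\|_X^2\qquad\text{for all }\phi\in X .
\]
\end{lem}

\begin{proof}
Let $\Pi_j$ be the projections onto increasing finite dimensional spaces whose union is dense among the even functions vanishing on $Z$. If the lemma fails, there are $\phi_j$ with $\|\phi_j\|_X=1$ and $F(\phi_j)+j\|\Pi_j\phi_j\|^2\le1/j$. Any weak limit $\phi$ vanishes outside $Z$ and has $F(\phi)\le0$, so $\phi=0$. Then $\|\phi_j\|\to0$ and $\|\nabla\phi_j\|^2\le\kappa\|\phi_j\|^2+1/j\to0$, a contradiction.
\end{proof}

For $p\in V$ we define the \emph{auxiliary functional}
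\[
\GG_p(\phi):=F(\phi)+\Lambda\|\Pi\phi-p\|^2 .
\]
It is strictly convex and coercive. Let $\phi_p$ be its minimizer in $\KK$, and set
\[
G(p):=\GG_p(\phi_p),\qquad q_p:=\Lambda(p-\Pi\phi_p)\in V .
\]
Since $\KK$ is a cone, the pair $(\phi,q)=(\phi_p,q_p)$ satisfies
\begin{equation}\label{EL}
\phi\in\KK,\qquad F(\phi,\psi)\ge\langle q,\psi\rangle\quad\text{for all }\psi\in\KK,\qquad F(\phi)=\langle q,\phi\rangle .
\end{equation}
It follows that
\begin{equation}\label{GF}
G(p)=F(\phi_p)+\Lambda^{-1}\|q_p\|^2=\langle q_p,p\rangle .
\end{equation}

\begin{lem}[Number of contact arcs]\label{l:arcs}
There is $k_0$ with the following property. If $(\phi,q)\in X\times V$ satisfies \eqref{EL}, there is a set $J\subset\T$ such that $\phi=0$ on $J$ and
\[
F(\phi,\psi)=\langle q,\psi\rangle\qquad\text{for all }\psi\in X\text{ vanishing on }J .
\]
The set $J$ is empty, or equal to $\T$, or a union of at most $k_0$ disjoint closed arcs of positive length.
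\end{lem}

\begin{proof}
Since $q=0$ on $Z$, \eqref{polar} and \eqref{EL} show that $|z|^\lambda\phi(z/|z|)$ is a solution in the open cone over $Z$. By Theorem~\ref{t:reg}, $\phi$ is continuous in $Z$. Its trace $f$ and the function $g$ of that theorem are continuous and nonnegative on $\T$, with $fg=0$, and
\begin{equation}\label{fg}
F(\phi,\psi)=\langle q,\psi\rangle+2\int_\T g\psi\,d\HH^1\qquad\text{for all }\psi\in X .
\end{equation}
An \emph{alternation of length $k$} is a cyclically ordered family $P_1,Q_1,\dots,P_k,Q_k\in\T$ with $f(P_i)>0$ and $g(Q_i)>0$.

\textbf{Step 1: Alternations produce zeros.} Let $Z^+:=Z\cap\{0<z_3<\ell/2\}$ and $\T':=Z\cap\{z_3=\ell/2\}$. The closure of each component $U$ of $Z^+\cap\{\phi\ne0\}$ contains a point of $\T'$ where $\phi\neq0$. Otherwise the even extension $\psi$ of $\phi\mathbf 1_U$ belongs to $X$, vanishes outside $Z$, and satisfies $g\psi=0$ on $\T$. Then \eqref{fg} gives $F(\psi)=F(\phi,\psi)=0$, against \eqref{band}. In particular, if $\phi=0$ on $\T'$, then $\phi=0$ on $Z^+$, and on $Z$ by analyticity.

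Consider an alternation of length $k\geq 2$. We have $\phi>0$ just above each $P_i$ and $\phi<0$ just above each $Q_i$. So each of these points is joined to $\T'$ by a simple path in $Z^+$ along which $\phi$ has the corresponding strict sign. Paths of opposite signs are disjoint. If two paths of the same sign met, they would contain an arc joining their base points. This arc would separate from $\T'$ one of the two arcs of $\T$ between the base points. That is impossible, since both arcs contain a base point of the opposite sign. Thus the $2k$ paths are disjoint, they reach $\T'$ in the same cyclic order, and $\phi$ has at least $2k$ zeros on $\T'$.

\textbf{Step 2: The length of alternations is bounded.} Suppose that pairs $(\phi_j,q_j)$ satisfying \eqref{EL} have alternations of length tending to infinity. Let $X_0$ be the finite dimensional space of all $\phi\in X$ that vanish on $Z$ and satisfy $F(\phi,\cdot)=\langle q,\cdot\rangle$ for some $q\in V$. Subtracting such a pair changes neither \eqref{EL} nor $\phi_j|_Z$. We may therefore assume that $\phi_j\perp X_0$ in $L^2(\sigma)$ and $\|\phi_j\|+\|q_j\|=1$.

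By \eqref{EL}, $\phi_j$ is bounded in $X$. A subsequence converges, weakly in $X$ and strongly in $L^2$, to a pair $(\phi,q)\neq(0,0)$ that satisfies \eqref{EL}. If $\phi$ vanished on $\T'$, Step 1 and \eqref{fg} would give $\phi\in X_0$, hence $\phi=0$ and $q=0$. So $\phi|_{\T'}\not\equiv0$. Near $\T'$ all the $\phi_j$ solve one elliptic equation with analytic coefficients. Their restrictions to $\T'$ therefore extend holomorphically to a fixed neighborhood, with uniform bounds. By Hurwitz's theorem they have boundedly many zeros, which contradicts Step 1.

\textbf{Step 3: Choice of $J$.} Take $J=\emptyset$ if $g\equiv0$, and otherwise $J=\T$ if $f\equiv0$. In the remaining case take an alternation of maximal length $k$. Between $P_i$ and $Q_i$ no point with $g>0$ precedes a point with $f>0$. So this arc has an interior point before which $g=0$ and after which $f=0$. The same holds between $Q_i$ and $P_{i+1}$, with the roles exchanged. These $2k$ points bound a set $J$ with $f=0$ on $J$ and $g=0$ outside $J$. We conclude by \eqref{fg}.
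\end{proof}

We parametrize $\T$ by longitude. Let $\Theta_k$ be the bounded open set of $\theta\in\R^{2k}$ with $|\theta_1|<2\pi$ and $\theta_1<\dots<\theta_{2k}<\theta_1+2\pi$. Put $J(\theta):=\bigcup_i[\theta_{2i-1},\theta_{2i}]$ and
\[
E_k(\theta,p):=\min\{\GG_p(\phi):\phi\in X,\ \phi=0\text{ on }J(\theta)\}.
\]
This is the energy of a linear problem. The next result is proved in the Appendix.

\begin{prop}\label{p:def}
The function $E_k$ is real analytic and definable on $\Theta_k\times V$.
\end{prop}

\begin{prop}[Gradient inequality]\label{p:KL}
For every $R>0$ there is a gauge $\omega$, a power gauge if $s\ne1/2$, such that
\[
\omega(|G(p)|)\le\|q_p\|^2\qquad\text{whenever }\|p\|<R .
\]
\end{prop}

\begin{proof}
Apply Lemma~\ref{l:arcs} to $(\phi_p,q_p)$, and suppose that $J=J(\theta)$ with $\theta\in\Theta_k$ and $k\le k_0$. By convexity, $\phi_p$ is the minimizer in the definition of $E_k(\theta,p)$, so $E_k(\theta,p)=G(p)$. The function $p'\mapsto\GG_{p'}(\phi_p)$ touches $E_k(\theta,\cdot)$ from above at $p$. Hence $\nabla_pE_k(\theta,p)=2q_p$.

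Let $\Phi_t$ be the flow of a smooth vector field which is supported in $Z$, is symmetric in $z_3$, is tangent to the parallels, and moves only the $i$-th endpoint, with unit speed. The function $t\mapsto\GG_p(\phi_p\circ\Phi_t^{-1})$ is smooth, by a change of variables. It has a minimum at $t=0$, because $\phi_p\circ\Phi_t^{-1}\in\KK$. It also touches $t\mapsto E_k(\theta+te_i,p)$ from above at $t=0$. Hence $\nabla_\theta E_k(\theta,p)=0$, and $|\nabla E_k(\theta,p)|=2\|q_p\|$.

If $J$ is empty or equal to $\T$, the same holds with $E_k$ replaced by a quadratic form in $p$. Theorem~\ref{t:kur}, applied to these finitely many functions, proves the claim when $|G(p)|\le t_0$. Otherwise \eqref{GF} gives $\|q_p\|\ge t_0/R$, and it suffices to truncate the gauge.
\end{proof}

\section{The epiperimetric inequality and its consequences}\label{s:epi}

\subsection{Epiperimetric inequality}

We first prove the inequality in the form it takes for solutions, which is the form used later.

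\begin{teo}\label{t:sol}
Let $\lambda\ge1$ and $M>0$. There is a gauge $\omega$, a power gauge if $s\ne1/2$, such that every solution $u$ in $B_4$ with $\|u\|_{L^2(B_4,\mu_a)}\le M$ satisfies
\[
\omega\big(|W_\lambda(u)|\big)\le\delta^2:=\int_{B_4}\big(|x\cdot\nabla u-\lambda u|^2+|\nabla_yu|^2\big)\,d\mu_a .
\]
\end{teo}

\begin{proof}
All constants depend only on $n,s,\lambda,M$. We divide the proof into four steps.

\textbf{Step 1: The comparison function.} Lemma~\ref{l:sub} gives $|u|\le C$ and
\begin{equation}\label{pt}
|x\cdot\nabla u-\lambda u|+|\nabla_yu|+|z\cdot\nabla_zu-\lambda u|\le C\delta\qquad\text{in }B_3 .
\end{equation}
Let $\phi^0:=u(0,\cdot)|_{\mathbb S^2}$. Integrating \eqref{pt}, first in $y$ and then along a ray in $z$, we get
\begin{equation}\label{near}
\big|u(y,z)-|z|^\lambda\phi^0(z/|z|)\big|\le C\delta+C\delta\,|z|^\lambda\Big|\int_{|z|}^1t^{-\lambda-1}dt\Big|\le C\delta\qquad\text{in }B_2 .
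\end{equation}
Set $p:=\Pi\phi^0$, so that $\|p\|\le C$, and define
\[
\phi:=\phi_p,\qquad\psi:=\phi^0-\phi,\qquad q:=q_p=\Lambda\Pi\psi,\qquad h:=|z|^\lambda\phi(z/|z|),\qquad v:=u-h .
\]
Let $\chi=\chi(y,|z|)$ be a Lipschitz function with compact support in $B_2$ and $0\le\chi\le1$. The function $(1-\chi)u+\chi h$ is admissible in \eqref{VI}. Also $u(y,r\,\cdot)\in\KK$ for almost every $(y,r)$. Hence \eqref{VI}, \eqref{polar} and \eqref{EL} give
\begin{equation}\label{two}
\int\nabla u\cdot\nabla(\chi v)\,d\mu_a\le0,\qquad\int\nabla h\cdot\nabla(\chi v)\,d\mu_a\ge\int\chi\,\tilde q\,v\,d\mu_a ,
\end{equation}
where $\tilde q:=|z|^{\lambda-2}q(z/|z|)$. Subtracting,
\begin{equation}\label{diff}
\int\nabla v\cdot\nabla(\chi v)\,d\mu_a\le-\int\chi\,\tilde q\,v\,d\mu_a .
\end{equation}
Since $2\lambda-2+a>-1$, we have $\|\tilde q\|_{L^2(B_2,\mu_a)}\le C\|q\|$.

\textbf{Step 2: The difference is of order $\delta$.} Fix a smooth $\chi\not\equiv0$ supported in $\{|y|<1/2,\ 1/2<|z|<3/2\}$, and write $v_{y,r}:=v(y,r\,\cdot)$. On the support of $\chi$, \eqref{pt} and \eqref{near} give the uniform estimates
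\[
v_{y,r}=r^\lambda\psi+O(\delta),\qquad\partial_rv=\lambda v/r+O(\delta),\qquad\nabla_yv=O(\delta).
\]
Put $\mathrm{Err}:=\delta(\|\psi\|+\delta)$. The $y$-derivatives contribute $O(\mathrm{Err})$ to the left side of \eqref{diff}. The radial derivatives contribute
\[
\lambda\iint r^{1+a}\langle v_{y,r},\partial_r(\chi v_{y,r})\rangle\,dr\,dy+O(\mathrm{Err})=-\kappa\iint\chi\,r^a\|v_{y,r}\|^2\,dr\,dy+O(\mathrm{Err}),
\]
by an integration by parts. So the left side of \eqref{diff} equals $\iint\chi r^aF(v_{y,r})+O(\mathrm{Err})$. Since $r^\lambda q=\Lambda\Pi v_{y,r}+O(\delta)$ in $L^2(\sigma)$, the right side equals $-\Lambda\iint\chi r^a\|\Pi v_{y,r}\|^2+O(\mathrm{Err})$. Lemma~\ref{l:coer} yields
\[
c\|\psi\|^2-C\delta^2\le\iint\chi\,r^a\big(F(v_{y,r})+\Lambda\|\Pi v_{y,r}\|^2\big)\,dr\,dy\le C\delta(\|\psi\|+\delta).
\]
Thus $\|\psi\|\le C\delta$ and $\|q\|\le C\delta$, and by \eqref{near} also $\|v\|_{L^2(B_2,\mu_a)}\le C\delta$. Now use \eqref{diff} with $\chi$ the square of a radial cut-off equal to $1$ on $B_{3/2}$. We obtain
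\begin{equation}\label{H1}
\|v\|_{H^1(B_{3/2},\mu_a)}+\|q\|\le C\delta .\end{equation}

\textbf{Step 3: The energies agree to second order.} Let $\chi=\chi(|x|)$ be smooth and nonincreasing, equal to $1$ on $B_1$ and supported in $B_{3/2}$. Consider the symmetric form
\begin{align*}
\WW(f_1,f_2)&:=\int\Big(\chi\nabla f_1\cdot\nabla f_2+\lambda\frac{\chi'}{|x|}f_1f_2\Big)d\mu_a\\
&=\int\nabla f_1\cdot\nabla(\chi f_2)\,d\mu_a-\int\frac{\chi'}{|x|}f_2\,(x\cdot\nabla f_1-\lambda f_1)\,d\mu_a .
\end{align*}
By the second expression, \eqref{two} and \eqref{H1}, we have $\WW(u,v)\le C\delta^2$ and $\WW(h,v)\ge-C\delta^2$. The difference of these two numbers is $\WW(v,v)=O(\delta^2)$. Hence both are $O(\delta^2)$, and
\[
\WW(u,u)-\WW(h,h)=\WW(u,v)+\WW(h,v)=O(\delta^2).
\]
By \eqref{Weiss}, $W(r)=W(1)+O(\delta^2)$ for $1\le r\le3/2$. So
\[
\WW(u,u)=-\int\chi'(r)\,r^{n-2+a+2\lambda}\,W(r)\,dr=c_1W_\lambda(u)+O(\delta^2).
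\]
By \eqref{polar}, \eqref{GF} and \eqref{H1},
\[
\WW(h,h)=c_2F(\phi)=c_2G(p)+O(\delta^2).
\]
Here $c_1$ and $c_2$ are positive constants.

\textbf{Step 4: Conclusion.} Step 3 gives $|W_\lambda(u)|\le C(|G(p)|+\delta^2)$. Proposition~\ref{p:KL} and \eqref{H1} give $\omega(|G(p)|)\le C\delta^2$. We conclude by \eqref{g2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:epi}]
Let $u$ minimize $W_\lambda$ in $\mathfrak A_c$, and put $\Delta:=W_\lambda(c)-W_\lambda(u)$. By convexity, $\int_{B_1}|\nabla(c-u)|^2d\mu_a\le\Delta$. The Poincar\'e inequality and the homogeneity of $c$ then give $\|u\|_{L^2(B_1,\mu_a)}\le CM$ and
\[
\int_{B_1}|x\cdot\nabla u-\lambda u|^2\,d\mu_a\le C\Delta,\qquad\int_{B_1}|\nabla_yu|^2\,d\mu_a\le2\Delta+2\int_{B_1}|\nabla_yc|^2\,d\mu_a .
\]
By \eqref{Weiss}, $|W_\lambda(c)|\le|W_\lambda(u_{0,1/4})|+C\Delta$. Apply Theorem~\ref{t:sol} to $u_{0,1/4}$, and then \eqref{g2} with $\delta^2=\Delta+\int_{B_1}|\nabla_yc|^2d\mu_a$.
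\end{proof}

\subsection{Frequencies of cylindrical solutions}

\begin{prop}\label{p:finite}
The set $\mathfrak F$ is locally finite.
\end{prop}

\begin{proof}
Suppose that $\lambda_j\in\mathfrak F$ converge to $\lambda$, with $\lambda_j\ne\lambda$. Let $u_j$ be corresponding solutions with unit norm in $L^2(\partial B_1,|x_n|^a)$. Then $W_\lambda(u_j)=\lambda_j-\lambda$ and $x\cdot\nabla u_j-\lambda u_j=(\lambda_j-\lambda)u_j$. Theorem~\ref{t:sol} gives $\omega(|\lambda_j-\lambda|)\le C|\lambda_j-\lambda|^2$, which contradicts \eqref{g1}.
\end{proof}

\subsection{Decay of the frequency}

From now on $u\not\equiv0$ is a solution in $B_1$. The next lemma says that the frequency drops by a definite amount at each scale, except near an $(n-4)$-plane.

\begin{lem}\label{l:drop}
Let $\lambda\ge1$ and $\rho\in(0,1/10]$. There are $\eps_0\in(0,1]$ and a gauge $\omega$, with $\omega(t)\le t/2$, for which the following holds. Let $0<\eps\le\eps_0$, and let $A\subset\Gamma_\lambda(u)$ satisfy $\operatorname{diam}A\le r$ and
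\[
\overline{B_{10r}(x)}\subset B_1,\qquad N^x(10r)\le\lambda+\eps\qquad\text{for all }x\in A .
\]
Then the set $\{x\in A:N^x(r)>\lambda+\eps-\omega(\eps)\}$ lies within distance $\rho r$ of an affine subspace of dimension $n-4$. If $s\neq1/2$, then $\omega$ is a power gauge whose exponent depends only on $n,s,\lambda$.
\end{lem}

\begin{proof}
Suppose not. Then the set contains points $x_0,\dots,x_{n-3}$, each at distance at least $\rho r$ from the affine span of the previous ones. After a translation, a rotation of $\{x_n=0\}$ and a rescaling, we may assume that $x_0=0$, $r=1$, $H(1)=1$, and that the points span $\{z=0\}$.

By \eqref{HW}, $H\le100$ on $(0,10]$. So $\|u\|_{L^2(B_{10},\mu_a)}\le M=M(n,s,\lambda)$. Since $H^{x_i}$ is nondecreasing and $B_9(x_i)\subset B_{10}$, we get $H^{x_i}(8)\le C$. Then \eqref{HW} gives $H^{x_i}(8)-H^{x_i}(6)\le C\eps$. Also $N^{x_i}(8)-N^{x_i}(6)\le\omega(\eps)$. Therefore
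\[
W^{x_i}(8)-W^{x_i}(6)\le C\big(\omega(\eps)+\eps^2\big).
\]
Let $w_i:=(x-x_i)\cdot\nabla u-\lambda u$. By \eqref{Weiss} and Lemma~\ref{l:sub}, $w_i^2\le C(\omega(\eps)+\eps^2)$ in $B_7(x_i)\supset B_4$. Since $w_0-w_i=x_i\cdot\nabla u$, we deduce
\[
w_0^2+|\nabla_yu|^2\le C(\rho)\big(\omega(\eps)+\eps^2\big)\qquad\text{in }B_4 .
\]
On the other hand $W_\lambda(u)=N(1)-\lambda>\eps/2$. If $\omega_*$ is the gauge of Theorem~\ref{t:sol}, we obtain
\[
\omega_*(\eps/2)\le C_*\big(\omega(\eps)+\eps^2\big),\qquad C_*=C_*(n,s,\lambda,\rho)\ge1 .
\]
Choose $\omega(t):=\omega_*(t/2)/(4C_*)$. By \eqref{g1}, choose $\eps_0$ so that $C_*\eps^2\le\omega_*(\eps/2)/4$ for $\eps\le\eps_0$. With these choices the last inequality is false.
\end{proof}

\begin{prop}[Decay of the frequency]\label{p:decay}
Let $\lambda\ge1$ and $d>n-4$. There are $c>0$, and $\eps_0$, $\omega$ as in Lemma~\ref{l:drop}, such that the sequence $\eps_{j+1}:=\eps_j-\omega(\eps_j)$ has the following property. For $\HH^d$-almost every $x_0\in\Gamma_\lambda(u)$,
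\begin{equation}\label{decay}
N^{x_0}(e^{-t})-\lambda\le\eps_{\lfloor ct\rfloor}\qquad\text{for all large }t .
\end{equation}
\end{prop}

\begin{proof}
Put $\eta:=(d-n+4)/6$. The number $\rho$ will be chosen in terms of $n$ and $\eta$. The set $\Gamma_\lambda(u)$ is a countable union of sets $A_0$, each satisfying the hypotheses of Lemma~\ref{l:drop} with $\eps=\eps_0$ and some $r=r_0$. Fix one of them and let $r_k:=\rho^kr_0$.

We construct successive partitions of $A_0$. Each set $A$ of generation $k$ has $\operatorname{diam}A\le r_k$ and carries a label $j$ such that $N^x(10r_k)\le\lambda+\eps_j$ on $A$. The set $A_0$ has label $0$. Given $A$ with label $j$, Lemma~\ref{l:drop} allows us to divide $\{x\in A:N^x(r_k)>\lambda+\eps_{j+1}\}$ into at most $C_n\rho^{4-n}$ sets of diameter at most $r_{k+1}$. These keep the label $j$. We divide the rest of $A$ into at most $C_n\rho^{1-n}$ sets of diameter at most $r_{k+1}$, and give them the label $j+1$. The labels have the required property because $10r_{k+1}\le r_k$.

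The number of sets of generation $k$ with label at most $\eta k$ is bounded by $(2C_n)^k\rho^{(4-n-3\eta)k}$. The $d$-th powers of their diameters add up to at most $r_0^d(2C_n\rho^{3\eta})^k$. Choose $\rho$ with $2C_n\rho^{3\eta}<1$. Then the points lying in such a set for infinitely many $k$ form an $\HH^d$-null set. Every other $x_0\in A_0$ satisfies $N^{x_0}(r_k)\le\lambda+\eps_{\lfloor\eta k\rfloor}$ for large $k$. By monotonicity, \eqref{decay} holds with $c=\eta/(2|\log\rho|)$.
\end{proof}

\subsection{Nondegeneracy and uniqueness of blow-ups}

\begin{prop}\label{p:uniq}
If \eqref{decay} holds at $x_0\in\Gamma_\lambda(u)$, then conclusions (ii) and (iii) of Theorem~\ref{t:main} hold at $x_0$.
\end{prop}

\begin{proof}
\textbf{Step 1: Summability.} The sequences $\eps_j$ and $b_j:=\omega(\eps_j)=\eps_j-\eps_{j+1}$ are nonincreasing and tend to $0$. Moreover
\[
\sum_j\sqrt{b_j}=\sum_j\frac{\eps_j-\eps_{j+1}}{\sqrt{\omega(\eps_j)}}\le\int_0^{\eps_0}\frac{dt}{\sqrt{\omega(t)}}<\infty .
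\]
By Cauchy condensation, $\sum_l2^l\sqrt{b_{2^l}}<\infty$. Since $\eps_{2^m}\le\sum_{l\ge m}2^lb_{2^l}$, it follows that
\begin{equation}\label{sum}
\sum_m\sqrt{2^m\eps_{2^m}}\le\sum_l\sum_{m\le l}2^{(m+l)/2}\sqrt{b_{2^l}}<\infty .
\end{equation}

\textbf{Step 2: Nondegeneracy.} Put $t_m:=2^m/c$. By \eqref{HW} and \eqref{decay}, for large $m$ the function $\log H^{x_0}(e^{-t})$ varies by at most $C2^m\eps_{2^m}$ on $[t_m,t_{m+1}]$. These numbers are summable by \eqref{sum}. Hence $H^{x_0}(0^+)>0$.

\textbf{Step 3: Convergence.} Let $U(t)$ be the restriction of $u_{x_0,e^{-t}}$ to $\partial B_1$, regarded as an element of $L^2(\partial B_1,|x_n|^a)$. By \eqref{Weiss}, H\"older's inequality and \eqref{HW},
\[
\int_{t_m}^{t_{m+1}}\|U'(t)\|\,dt\le\big(t_m\,W^{x_0}(e^{-t_m})\big)^{1/2}\le C\sqrt{2^m\eps_{2^m}} .
\]
By \eqref{sum}, $U(t)$ converges, and by Step 2 its limit is not zero. The functions $u_{x_0,r}$ are precompact for locally uniform convergence, by Theorem~\ref{t:reg}. Every limit is a $\lambda$-homogeneous solution with trace $\lim U(t)$. This proves (ii).

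If $s\ne1/2$, then $\omega$ is a power gauge with exponent $1+\gamma$, and so $\eps_j\le Cj^{-1/\gamma}$. Summing the last estimate over $m\ge m_0$ gives (iii) with $\alpha=(1-\gamma)/(2\gamma)$.
\end{proof}

\section{The size of the exceptional set}\label{s:size}

\begin{proof}[Proof of Theorem~\ref{t:main}]
The set $\mathfrak F$ is locally finite by Proposition~\ref{p:finite}. Let $\Sigma$ be the set of free boundary points at which one of the conclusions fails, and let $d>n-4$. By Theorem~\ref{t:strat}, the points whose frequency is not in $\mathfrak F$ form an $\HH^d$-null set. For each of the countably many $\lambda\in\mathfrak F$, Propositions~\ref{p:decay} and~\ref{p:uniq} give $\HH^d(\Sigma\cap\Gamma_\lambda(u))=0$. Hence $\HH^d(\Sigma)=0$.
\end{proof}

\begin{oss}
A solution in $\R^m$ extends to $\R^n$ by adding $n-m$ dummy variables, and each exceptional point then produces an exceptional set of dimension $n-m$. Taking $m=3$, we see that Theorem~\ref{t:main} leaves no exceptional point in $\R^3$. Taking $m=4$, we see that any bound smaller than $n-4$ would imply uniqueness at every point in $\R^4$.
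\end{oss}

\appendix
\section{Appendix}

We prove Proposition~\ref{p:def}. The difficulty is that the endpoints may collide, at several scales at once. We separate the scales by induction on the number of endpoints.

\textbf{Step 1: Tame maps.} Let $Y$ be a definable set. A map $T$ from $Y$ to a Banach space is \emph{tame} if $Y$ is a finite union of definable sets on each of which $T=\Phi\circ\iota$. Here $\iota$ is a bounded definable map into some $\R^d$, and $\Phi$ is real analytic near the closure of the image of $\iota$. The following properties hold.
\begin{itemize}
\item[(a)] A real function is tame if and only if it is bounded and definable. Tameness is preserved by sums, by bounded multilinear operations, and by precomposition with definable maps.
\item[(b)] If $Y$ is bounded and $T$ is tame near each point of $\overline Y$, then $T$ is tame.
\item[(c)] If a tame operator has uniformly bounded inverses, then its inverse is tame.
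\end{itemize}
Properties (a) and (b) follow from the definition and compactness. For (c), note that $\Phi$ is invertible on the closure of the image of $\iota$, hence near it.

Now let $B$ be a tame quadratic form on a sum $\HH_1\oplus\HH_2$ of Hilbert spaces, with $B_{11}$ positive definite. Minimizing over $\HH_1$ gives the form $B_{22}-B_{21}B_{11}^{-1}B_{12}$. It is tame in each of the following cases.
\begin{itemize}
\item[(d)] $B_{11}\ge c$ for a constant $c>0$.
\item[(e)] $B_{11}\ge c$ on a fixed closed hyperplane, $B_{11}\ge c\epsilon$ on $\HH_1$, and $\epsilon^{-1/2}B_{12}$ is tame, for a bounded definable function $\epsilon>0$.
\end{itemize}
Case (d) follows from (c). In case (e), let $e$ be the unit normal of the hyperplane. Let $K$ be the inverse of the restriction of the form $B_{11}$ to the hyperplane, extended by $Ke=0$. Put $v:=e-KB_{11}e$ and $m:=B_{11}[v]\ge c\epsilon$. Then $K$, $v$ and $m$ are tame, and
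\[
B_{11}^{-1}=K+m^{-1}v\otimes v .
\]
The function $\epsilon/m$ is bounded and definable. So $\epsilon B_{11}^{-1}$ is tame, which proves (e).

\textbf{Step 2: The problem in a half-disc.} Let $D:=\{\zeta\in\mathbb C:|\zeta|<1,\ \im\zeta>0\}$ and
\[
\EE_\tau(v;U):=\int_U\Big(|\nabla v|^2-\frac{4\kappa\tau\,v^2}{(1+\tau|\zeta|^2)^2}\Big)\Big(\frac{\im\zeta}{1+\tau|\zeta|^2}\Big)^a\,d\mathcal L^2 .
\]
For $\tau>0$, $(2\sqrt\tau)^a\EE_\tau$ is the integral defining $F$, written in the stereographic coordinate $\sqrt\tau\zeta$ centered at a point of $\T$. The form is invariant under the maps $M_{c,\tau}(\zeta):=(\zeta+c)/(1-\tau c\zeta)$, $c\in\R$, and
\[
\EE_\tau(v;\rho D)=\rho^a\,\EE_{\rho^2\tau}(v(\rho\,\cdot);D).
\]
We consider $\tau\le\tau_0$, with $\tau_0$ small in terms of $s$ and $\lambda$. By the Poincar\'e inequality,
\begin{equation}\label{poinc}
\EE_\tau(v;D)\ge\tfrac12\EE_0(v;D)\qquad\text{if }v=0\text{ on }\{|\zeta|=1\}.
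\end{equation}

Points $0=\xi_1<\dots<\xi_m\le1/2$ divide $(-1,1)$ into intervals. We require $v$ to vanish on every other interval; both choices are treated together. Let $j\in\{0,1,2\}$ be the number of outermost intervals on which $v$ vanishes. Consider the operator $-\sin^{-a}\vartheta\,\partial_\vartheta(\sin^a\vartheta\,\partial_\vartheta)$ on $(0,\pi)$, with the corresponding Dirichlet or natural conditions. Its eigenfunctions are Jacobi polynomials in $\cos\vartheta$, multiplied by a factor $(1\mp\cos\vartheta)^s$ for each Dirichlet end. They form an orthonormal basis $(e_k)_{k\ge0}$ of $L^2(\sin^a\vartheta\,d\vartheta)$, with eigenvalues
\[
\beta_k^2-a^2/4,\qquad\beta_k:=|k+js+a/2| .
\]
We have $\beta_1>\beta_0\ge|a|/2$, and $\beta_k=\beta_1+k-1$ for $k\ge1$. Integer values of $\beta_k$ occur only if $s=1/2$.

By separation of variables, the traces on a semicircle of functions with these boundary conditions form the Hilbert space
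\[
\mathcal Y:=\Big\{\sum g_ke_k:\sum(1+k)g_k^2<\infty\Big\}.
\]
For $g\in\mathcal Y$, let $Q(\tau,\xi)[g]$ be the minimum of $\EE_\tau(v;D)$ among the admissible $v$ with trace $g$. This is a bounded quadratic form on $\mathcal Y$. Let $Y_m$ be the set of $(\tau,\xi)$ with $0<\tau\le\tau_0$ and $\xi_m\le1/8$. Let $Y_m'$ be the analogous set with $\xi_m=1/2$.

We claim that $Q$ is tame on $Y_m$. For $m=1$ only $\tau$ varies, and the claim follows from (d) and \eqref{poinc}. Steps 3 and 4 give the inductive step.

\textbf{Step 3: If $m\ge2$ and $Q$ is tame on $Y_m'$, then it is tame on $Y_m$.} Put $\rho:=2\xi_m\le1/4$ and $L:=\log(1/\rho)$. Let $T[g,f]$ be the least energy in $D\setminus\rho D$ with outer trace $g$ and inner trace $\rho^{-a/2}f$. Then
\begin{equation}\label{glue}
Q(\tau,\xi)[g]=\min_{f\in\mathcal Y}\big\{T[g,f]+Q(\rho^2\tau,\xi/\rho)[f]\big\}.
\end{equation}
Set $\epsilon:=\rho^{2\beta_0}$ if $\beta_0>0$, and $\epsilon:=1/L$ if $\beta_0=0$. We verify the hypotheses of (e).

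Write $\zeta=e^{t+i\vartheta}$, $w:=\tau e^{2t}$ and $v=e^{-at/2}(1+w)^{a/2}\sum\psi_k(t)e_k(\vartheta)$. The energy in $D\setminus\rho D$ becomes
\begin{equation}\label{modes}
\sum_k\bigg(\int_{-L}^0\Big(\psi_k'^2+\big(\beta_k^2+P(w)\big)\psi_k^2\Big)dt-\frac a2\Big[\frac{1-w}{1+w}\,\psi_k^2\Big]_{-L}^0\bigg),
\end{equation}
where $P(w):=-(4\kappa+a^2+2a)\,w/(1+w)^2=\sum_{l\ge1}P_lw^l$. The boundary values are
\[
\psi_k(0)=(1+\tau)^{-a/2}g_k,\qquad\psi_k(-L)=(1+\rho^2\tau)^{-a/2}f_k .
\]
The boundary terms in \eqref{modes} are tame and do not couple $g$ with $f$. The least value of the integral is $[\psi_k\psi_k']_{-L}^0$, where $\psi_k$ solves $\psi''=(\beta_k^2+P(w))\psi$.

For $\beta=\beta_k>0$ this equation has the solutions
\[
\psi^+=e^{\beta t}A(w),\qquad\psi^-=e^{-\beta t}B(w)+c\,t\,\tau^\beta\psi^+ .
\]
Here $A=\sum A_iw^i$ and $B=\sum B_iw^i$, with $A_0=B_0=1$ and
\[
4i(i+\beta)A_i=\sum_{l=1}^iP_lA_{i-l},\qquad4i(i-\beta)B_i+2c(2i-\beta)A_{i-\beta}=\sum_{l=1}^iP_lB_{i-l}.
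\]
If $\beta$ is not an integer, then $c=0$. Otherwise $A_{i-\beta}=0$ for $i<\beta$, the equation with $i=\beta$ determines $c$, and we set $B_\beta=0$. The nonzero numbers $|i-\beta_k|$ are bounded away from $0$, and $|P_l|\le C2^l$. By induction,
\[
|A_i|,|B_i|\le C_0^i,\qquad|c|\le C_0^\beta,
\]
with $C_0$ independent of $k$. So, as sequences in $k$, the quantities $A(w)$, $B(w)$ and $c\tau^\beta$ are analytic functions of small $w$ and $\tau$ with values in $\ell^\infty$.

The sequences $\rho^{\beta_k}$ and $\epsilon^{-1/2}\rho^{\beta_k}$ are tame in $\ell^\infty$, since $\rho^{\beta_k}=\rho^{\beta_1}\rho^{k-1}$ for $k\ge1$. When the $\beta_k$ are integers, the sequence $L\rho^{2\beta_k}=(L\rho^2)\rho^{2\beta_k-2}$ is tame as well. Logarithms occur only for $s=1/2$.

Let $\mathcal V_k$ be the $2\times2$ matrix whose columns are the values of $\psi^+$ and of $\rho^\beta\psi^-$ at $t=0$ and $t=-L$. Let $\mathcal D_k$ be the same matrix for the derivatives, divided by $\beta$. By the previous remarks, both sequences of matrices are tame in $\ell^\infty$, and their off-diagonal entries are $\rho^{\beta_k}$ times tame sequences. Moreover
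\[
\mathcal V_k=\begin{pmatrix}1&\rho^{\beta_k}\\\rho^{\beta_k}&1\end{pmatrix}+O(\tau)
\]
uniformly in $k$, so the inverses are uniformly bounded. The form $[\psi_k\psi_k']_{-L}^0$ has matrix $\beta_k\operatorname{diag}(1,-1)\mathcal D_k\mathcal V_k^{-1}$, and $\beta_k\le C(1+k)$. Hence these modes contribute a tame form on $\mathcal Y\oplus\mathcal Y$, whose mixed part is $\sqrt\epsilon$ times a tame form.

If $\beta_0=0$, one mode remains. For it we use the solutions $A(w)$ and $(tA(w)+B(w))/L$, where $A$ and $B$ are analytic, $A(0)=1$ and $B(0)=0$. Their matrix of values is $\left(\begin{smallmatrix}1&0\\1&-1\end{smallmatrix}\right)+O(\tau)$. Their derivatives are bounded at $t=0$ and are $O(1/L)$ at $t=-L$. So the symmetric matrix of this mode is bounded and definable, and its off-diagonal entry is $O(1/L)$. By (a), it has the same properties as above.

It remains to check coercivity. For $g=0$, the expression in braces in \eqref{glue} is the energy of a function on $D$ that vanishes on $\{|\zeta|=1\}$. By \eqref{poinc}, and \eqref{modes} with $\tau=0$, it is at least
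\[
\frac12\sum_k\Big(\beta_k\coth(\beta_kL)+\frac a2\Big)f_k^2\ \ge\ c\,\epsilon f_0^2+c\sum_{k\ge1}(1+k)f_k^2 .
\]
Here $\beta\coth(\beta L)$ means $1/L$ for $\beta=0$, and we used $\coth(\beta L)\ge1+2\rho^{2\beta}$. Thus (e) applies to \eqref{glue}, with the hyperplane $\{f_0=0\}$.

\textbf{Step 4: If $m\ge2$ and $Q$ is tame on $Y_1,\dots,Y_{m-1}$, then it is tame on $Y_m'$.} By (b), it suffices to work near a point $(\tau^*,\xi^*)$ of the closure of $Y_m'$. Let $c_1^*,\dots,c_l^*$ be the distinct coordinates of $\xi^*$. They include $0$ and $1/2$, so $l\ge2$. For nearby $(\tau,\xi)$ the points $\xi_i$ form $l$ clusters, each with fewer than $m$ points. Let $c_i$ be the first point of the $i$-th cluster.

Fix $b>0$ so small that the half-discs $M_{c_i^*,\tau^*}(2bD)$ are disjoint and contained in $\frac34D$. Remove from $D$ the holes $M_{c_i,\tau}(bD)$. In the coordinate $\zeta\mapsto M_{c_i,\tau}(b\zeta)$, the $i$-th cluster becomes a configuration $\xi^{(i)}$. It depends definably on $(\tau,\xi)$, and $(b^2\tau,\xi^{(i)})\in Y_{m_i}$ with $m_i<m$. The least energy in the $i$-th hole, for a given trace, is $b^aQ(b^2\tau,\xi^{(i)})$, which is tame by assumption.

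We pull the perforated domain back to its position for $(\tau^*,\xi^*)$ by the diffeomorphism
\[
\Phi(\zeta):=\zeta+\sum_i\chi_i(\zeta)\big(M_{c_i,\tau}\circ M_{c_i^*,\tau^*}^{-1}(\zeta)-\zeta\big).
\]
The $\chi_i$ are fixed real cut-offs, even in $\im\zeta$, equal to $1$ near the $i$-th reference hole and supported in the larger half-disc and its reflection. The map $\Phi$ preserves the real axis and matches the parametrizations of the boundaries of the holes. Both $\nabla\Phi$ and $\im\Phi/\im\zeta$ depend analytically on $(\tau,c_1,\dots,c_l)$ in $L^\infty$, and they are close to the identity and to $1$ respectively. All the points $\xi_i$ lie in the holes, so the boundary conditions on the reference domain are fixed.

The pulled-back energy is therefore an analytic family of bounded forms on a fixed Hilbert space. Adding the least energies of the holes gives a tame form. By \eqref{poinc}, it is uniformly coercive on the functions with zero outer trace. By (d), $Q$ is tame near $(\tau^*,\xi^*)$. This proves the claim of Step 2.

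\textbf{Step 5: Conclusion.} We repeat Step 4 on the upper hemisphere, near a point of $\overline{\Theta_k}$. The endpoints form clusters on $\T$. Around the first point of each cluster we remove a geodesic half-disc of fixed small radius, contained in $Z$. By Step 2, the least energy in each hole is a constant multiple of a form $Q$, and so it is tame in $\theta$.

We bring the holes to a fixed position by adding to the longitude a combination of cut-offs supported in $Z$, with the displacements of the centers as coefficients. This map preserves $z_3$. It does not affect $\Pi$, since the elements of $V$ vanish on $Z$. After minimizing in the holes, $\GG_p(\phi)$ becomes a tame quadratic form in $(\phi,p)$ on a fixed space. It is uniformly coercive in $\phi$ by Lemma~\ref{l:coer}. By (d) and (b), $\theta\mapsto E_k(\theta,\cdot)$ is a tame map into the quadratic forms on $V$. By (a), $E_k$ is definable.

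Near a point of $\Theta_k$ itself, every cluster is a single point and the forms of the holes do not depend on $\theta$. The same construction then shows that $E_k$ is real analytic. \qed

\end{document}
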